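\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ll}{\mathcal L}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Op}{Op}
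\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\im}{im}
\newcommand{\Id}{{\rm Id}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{theorintro}{Theorem}
\renewcommand{\thetheorintro}{\Alph{theorintro}}
\newtheorem*{Ghys}{Ghys's rigidity theorem}
\theoremstyle{definition}
\newtheorem{remark}[theor]{Remark}
\numberwithin{equation}{section}

\title[Differentiable rigidity in higher Teichm\"uller theory]{Differentiable rigidity\\ for Hitchin and convex projective representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every smooth action of a closed surface group on $\R\PP^{d-1}$ that is close to a Hitchin action is smoothly conjugate to a Hitchin action. The Hitchin component is therefore an open subset of the moduli space of all smooth actions on projective space. This extends to every $d$ the local rigidity theorem of Ghys for Fuchsian groups acting on the circle. The same conclusion holds for holonomies of closed strictly convex projective manifolds.
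\end{abstract}
\maketitle

\section{Introduction}
Teichm\"uller space can be recognized inside much larger spaces of group actions. Goldman \cite{Gol} showed that a representation of a closed surface group into $\PSL(2,\R)$ with maximal Euler number is Fuchsian, and Matsumoto \cite{Mat} that an action by circle homeomorphisms with maximal Euler number is semiconjugate to a Fuchsian one. The differentiable version is due to Ghys, who first proved it for small perturbations of Fuchsian actions:

\begin{Ghys}[\cite{Gh92,Gh93}]
A smooth action of a closed surface group on the circle with maximal Euler number, and in particular any smooth action close to a Fuchsian one, is smoothly conjugate to a Fuchsian action.
\end{Ghys}

Thus enlarging $\PSL(2,\R)$ to the group of all diffeomorphisms of the circle creates no new deformations. Local rigidity theorems in higher dimension were obtained by Kanai \cite{Kan} and Katok--Spatzier \cite{KS} for cocompact lattices of higher rank acting on flag manifolds. For lattices of rank one see \cite{Yue,CNS}, and for certain solvable groups acting on spheres see Asaoka \cite{Asa}.

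Our goal is to prove the local form of Ghys's theorem for the higher Teichm\"uller spaces of Hitchin and of Benoist in $\PGL(d,\R)$. The main step is of independent interest: we compute the first cohomology of these groups with coefficients in the smooth vector fields on projective space.

\subsection{Higher Teichm\"uller spaces in $\PGL(d,\R)$}
We consider two classes of representations $\rho_0:\G\to\PGL(d,\R)$.
\begin{itemize}
\item[(H)] $d\geq3$, $\G$ is the fundamental group of a closed oriented surface of genus at least two, and $\rho_0$ is a \emph{Hitchin representation}: it can be deformed to the composition of a Fuchsian representation with the irreducible representation of dimension $d$ \cite{Hit,Lab}.
\item[(C)] $d\geq4$ and $\rho_0$ is the holonomy of a closed \emph{strictly convex projective manifold} $\G\backslash\Omega$ of dimension $d-1$. Closed hyperbolic manifolds are the case in which $\Omega$ is an ellipsoid. (Oriented convex projective surfaces belong to (H).)
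\end{itemize}
Each class is a union of components of $\Hom(\G,\PGL(d,\R))$ consisting of discrete and faithful representations \cite{Lab,Kos,Ben05}.

Higher Teichm\"uller theory asks which properties of Teichm\"uller space survive in such components, and in those of maximal representations \cite{BIW}; see \cite{Wie}. The work of Fanoni and Pozzetti \cite{FP}, which was our starting point, answers this question for Basmajian's identity. They express the Finsler length of a boundary component, for a maximal representation into $\Sp(2n,\R)$, as a sum over the gaps of the limit set, and they characterize diagonal embeddings by the resulting inequalities. Here we also follow the variation of a quantity along the limit set, but our conclusion comes from the absence of gaps.

\subsection{Main results}
Smooth means $C^\infty$. Two actions are close if they are close on a fixed finite generating set.

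\begin{theorintro}\label{thm:main}
Let $\rho_0:\G\to\PGL(d,\R)$ be as in {\rm (H)} or {\rm (C)}. There is an integer $R$ such that, for every action $\alpha:\G\to\Diff^\infty(\R\PP^{d-1})$ that is sufficiently $C^R$-close to $\rho_0$, there are a smooth diffeomorphism $h$ and a representation $\rho:\G\to\PGL(d,\R)$ of the same class with
\[h\circ\alpha(\g)\circ h^{-1}=\rho(\g)\qquad\text{for all }\g\in\G.\]
The pair $(h,\rho)$ is unique up to the action of $\PGL(d,\R)$. It can be chosen so that $\rho\to\rho_0$, and $h\to\Id$ in $C^1$, as $\alpha\to\rho_0$ in $C^R$.
\end{theorintro}

The perturbation is not assumed to preserve any structure, and $\rho_0$ need not be Zariski dense or close to the Fuchsian locus.

\begin{cor}\label{cor:open}
The space of $\PGL(d,\R)$-conjugacy classes of representations of class {\rm (H)} or {\rm (C)} maps homeomorphically onto an open subset of
\[\Hom\big(\G,\Diff^\infty(\R\PP^{d-1})\big)\big/\Diff^\infty(\R\PP^{d-1}).\]
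\end{cor}

In particular, the fundamental groups of the infinitely many projectively rigid closed hyperbolic $3$-manifolds of \cite{HP} act on $\R\PP^3$ with no nontrivial small smooth deformation at all, although they act properly on an open ball. For the Hitchin representations into $\PSp(2n,\R)$, which are maximal, we obtain a contact version:

\begin{cor}\label{cor:contact}
Let $\rho_0:\G\to\PSp(2n,\R)$ be Hitchin, with $n\geq2$. Every action on $\R\PP^{2n-1}$ by smooth contactomorphisms that is sufficiently close to $\rho_0$ is conjugate, by a contactomorphism, to a Hitchin representation into $\PSp(2n,\R)$.
\end{cor}

\begin{remark}
The surface has to be closed. For a free group one can perturb the derivative of a generator at its attracting fixed point and leave it unchanged at the repelling one, which is impossible for a projective map. Moreover, rigidity is not a formal consequence of belonging to a higher Teichm\"uller space: it fails for diagonal embeddings into $\Sp(4,\R)$ acting on the Lagrangians (Proposition \ref{prop:flexible}). Theorem \ref{thm:main} is local, and we do not prove an analogue of the global part of Ghys's theorem.
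\end{remark}

Let $\fX$ be the space of smooth vector fields on $\R\PP^{d-1}$, and let $\fg=\mathfrak{sl}(d,\R)\subset\fX$ be the subspace of projective vector fields. The infinitesimal version of Theorem \ref{thm:main} is the following.

\begin{theorintro}\label{thm:coh}
For $\rho_0$ as in {\rm (H)} or {\rm (C)} we have $H^0(\G,\fX/\fg)=H^1(\G,\fX/\fg)=0$. In particular $H^1(\G,\fX)=H^1(\G,\fg)$.
\end{theorintro}

To our knowledge, what was known about nonlinear perturbations of these actions is structural stability on the limit set. It was proved by Kapovich, Kim and Lee \cite{KKL}, following Sullivan \cite{Sul}, and gives a topological conjugacy on a nowhere dense subset. The main difference from the case of lattices is that our groups have infinite covolume, and their actions on projective space are not minimal.

Several ingredients have earlier sources. The use of contraction and of the Schwarzian derivative goes back to \cite{Gh92,Kan}, and our potentials are a linear version of nonstationary normal forms \cite{GK}. Proposition \ref{prop:sewing} uses the sewing argument from the theory of rough paths \cite{Gub}. The passage from cohomology to rigidity follows Weil \cite{Wei}; see Fisher \cite{Fis} for diffeomorphism groups. We carry it out with an iteration as in \cite{DK}, and the homotopy that provides the estimates is similar to the pushing maps of Bieri and Renz \cite{BR}.

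\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the properties of boundary maps that we need and introduces the Fantappi\`e transform. Section \ref{sec:strategy} recalls the mechanism behind rigidity on the circle and explains what changes in higher dimension. Theorem \ref{thm:coh} is proved in Section \ref{sec:coh} and turned into an estimate in Section \ref{sec:tame}. In the final section we prove Theorem \ref{thm:main}, discuss diagonal embeddings, and deduce the corollaries.

\section{Boundary maps and homogeneous functions}\label{sec:prelim}
We set $V=\R^d$, $\PP=\PP(V)$ and $G=\PGL(V)$. We lift $\rho_0$ to $\SL^\pm(V)$, preserving a convex cone over $\Omega$ in case (C), and write $\g v$ for the resulting action. The group $\G$ is hyperbolic. We fix a finite generating set $S$, and by a \emph{ray} we mean a geodesic ray $(\g_n)_{n\geq0}$ in the Cayley graph with $\g_0=1$. Recall that $\G$ acts minimally on $\partial\G$, and that the pairs $(\g^+,\g^-)$ of attracting and repelling fixed points are dense in $\partial\G\times\partial\G$.

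\subsection{The Anosov property}
Let $\Theta=\{1,\dots,d-1\}$ in case (H) and $\Theta=\{1,d-1\}$ in case (C). The representation is $k$-Anosov for every $k\in\Theta$ \cite{Lab,Ben04,GW}. So there are continuous equivariant maps $\xi^k$ from $\partial\G$ to the Grassmannian of $k$-planes, with $\xi^k(\eta)\oplus\xi^{d-k}(\eta')=V$ for $\eta\neq\eta'$. There are also $C,\eps>0$ such that, for every ray $(\g_n)$ converging to $\eta$,
\begin{equation}\label{eq:anosov}
|\g_n^{-1}w|\,\dist(v,\xi^k(\eta))\leq Ce^{-\eps n}\,|w|\,|\g_n^{-1}v|\qquad\text{for all }w\in\xi^k(\eta),\ v\in V.
\end{equation}
We write $H_\eta=\xi^{d-1}(\eta)=\ker\ell_\eta$, where $|\ell_\eta|=1$, and
\[\xi^*(\eta)=[\ell_\eta]\in\PP(V^*),\qquad A_\eta=\{\ell_\eta=1\},\qquad B_\eta=\PP\setminus\PP(H_\eta).\]
The lines $\xi^1(\eta)$ span $V$, and the charts $B_\eta$ cover $\PP$.

In case (C), $\xi^1$ identifies $\partial\G$ with the strictly convex $C^1$ sphere $\partial\Omega$, and $H_\eta$ is its tangent hyperplane \cite{Ben04}. In case (H) we identify $\partial\G$ with the unit circle by means of a hyperbolic structure. In both cases $\partial\G$ inherits a Euclidean distance for which $\G$ acts by Lipschitz maps. There are $\kappa,D>0$ such that rays $(\g_n)$, $(\g'_n)$ converging to $\eta$, $\eta'$ satisfy
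\begin{equation}\label{eq:visual}
|\eta-\eta'|\leq e^{-\kappa n}\quad\Longrightarrow\quad \dist(\g_n,\g_n')\leq D.
\end{equation}
Indeed, this holds for rays in the Hilbert metric, since a point at distance $n$ from the base point is at Euclidean distance at least ${\rm const}\cdot e^{-2n}$ from the boundary. It passes to the Cayley graph by quasi-isometry.

\subsection{Roots}
In this subsection we are in case (H). The limit curve of a Hitchin representation is a Frenet curve \cite[Theorem 1.4]{Lab}. For the contragredient representation this says the following. If $s_1,\dots,s_k$ are distinct and $m=m_1+\dots+m_k\leq d$, then
\begin{equation}\label{eq:frenet}
\bigcap_i\xi^{d-m_i}(s_i)\ \text{ has codimension $m$, and tends to $\xi^{d-m}(s)$ as all $s_i\to s$.}
\end{equation}
We call $s$ a \emph{root} of $x=[v]\in\PP$ if $v\in H_s$. Its \emph{multiplicity} is the largest $m$ with $v\in\xi^{d-m}(s)$. By \eqref{eq:frenet} a point has at most $d-1$ roots, counted with multiplicity. We put $f_v(s)=\ell_s(v)$, where $\ell_s$ is chosen locally continuously.

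\begin{lem}\label{lem:roots}The following hold.
\begin{enumerate}
\item If $s$ has multiplicity $m$ for $x$, there is an arc around $s$ in which every point near $x$ has at most $m$ roots, counted with multiplicity.
\item The points with only simple roots are dense in $\PP$.
\item The function $f_v$ changes sign at a root if and only if its multiplicity is odd.
\item If $1\leq k\leq d-1$ and $d-1-k$ is even, then for any distinct $s_1,\dots,s_k$ there is a point that has exactly these roots, all simple.
\end{enumerate}
\end{lem}
\begin{proof}
If (1) failed, \eqref{eq:frenet} would give $x\subset\xi^{d-m-1}(s)$.

For (2), let $x$ have roots $s_i$ with multiplicities $m_i$. In the transverse intersection $\bigcap\xi^{d-m_i}(s_i)$, replace each term by the intersection of $m_i$ hyperplanes $H_t$, with distinct $t$ close to $s_i$. The new subspace contains a point $x'$ close to $x$. By (1), the roots of $x'$ are exactly these points $t$, and they are simple.

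If $f_v$ did not change sign at a simple root, some small perturbation of $v$ would have two roots nearby, contradicting (1). The general case of (3) follows by comparing $x$ with $x'$.

For (4) we may assume $k<d-1$. By \eqref{eq:frenet} there are $v,v'$ that have simple roots at the $s_i$ and $(d-1-k)/2$ further double roots, the two sets of double roots being disjoint. By (3) we can assume that $f_vf_{v'}\geq0$ everywhere. Then $[v+tv']$ has the required property for small $t>0$.
\end{proof}

\subsection{Homogeneous maps and vector fields}
Let $W$ be a finite-dimensional $\G$-module. We denote by $\Hh(W)$ the space of smooth maps $f:V\setminus0\to W$ that are \emph{homogeneous}, meaning that $f(tv)=tf(v)$ for all $t\in\R^*$. The action is $(\g f)(v)=\g\cdot f(\g^{-1}v)$.

\begin{lem}\label{lem:contraction}
There is $A=A(W)$ such that, for $f\in\Hh(W)$, a ray $(\g_n)$ converging to $\eta$, a point $v\in A_\eta$ and unit vectors $w_i\in H_\eta$,
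\[|\nabla^j(\g_nf)(v)(w_1,\dots,w_j)|\leq C_j(f)\,|v|\,e^{(A-\eps j)n}.\]
Moreover, if $\g f-f$ is linear for all $\g\in\G$, then $f$ is linear.
\end{lem}
\begin{proof}
By homogeneity the left-hand side is at most a constant times
\[\|\g_n\|_{\End(W)}\,|\g_n^{-1}v|\,\prod_i\frac{|\g_n^{-1}w_i|}{|\g_n^{-1}v|},\]
so the estimate follows from \eqref{eq:anosov}. If all $\g f-f$ are linear, the estimate shows that the high derivatives of $f|_{A_\eta}$ vanish. Hence $f=Q/\ell_\eta^m$ for a homogeneous polynomial $Q$ of degree $m+1$. Since $f$ is bounded on the unit sphere, $\ell_\eta^m$ divides $Q$.
\end{proof}

A homogeneous $V$-valued map $f$ projects to a vector field $\pi(f)$ on $\PP$. The projection $\pi:\Hh(V)\to\fX$ has an equivariant section, the divergence-free lift, which sends $\fg$ to $\End(V)$.

Let $\Tt=\Sym^2T^*\PP\otimes T\PP$. The \emph{Schwarzian} $\Ss X$ of a vector field $X$ is the section of $\Tt$ given, in any affine chart, by the trace-free part of the Hessian of $X$. It is classical that $\Ss$ is well defined and $G$-equivariant, and that its kernel on any connected open set is $\fg$ (see \cite{OT}; here we use $d\geq3$).

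\begin{lem}\label{lem:poly}
Let $g={\rm diag}(\lambda_1,\dots,\lambda_d)$ with $\lambda_1>\dots>\lambda_d>0$. Every smooth $g$-invariant section $J$ of $\Tt$ over the affine space $\{x_{d-1}=1,\ x_d=0\}$ is polynomial in the chart $\{x_{d-1}=1\}$.
\end{lem}
\begin{proof}
In this chart $g$ is linear, and $g^{-1}$ contracts the given affine space. Invariance reads $J(x)=M^nJ(g^{-n}x)$ for a constant matrix $M$. Differentiating sufficiently often and letting $n\to\infty$, we see that the high derivatives of $J$ vanish.
\end{proof}

\subsection{The Fantappi\`e transform}
A \emph{distribution} will be a continuous linear map $q$ from the space of smooth homogeneous functions $V^*\setminus0\to\R$ to $V$. Its support is a subset of $\PP(V^*)$. We call $q$ \emph{balanced} if it vanishes on linear functions. If $\ell(v)\neq0$ for all $[\ell]\in\supp q$, we set
\[\Ff q(v)(w,w')=\Big\langle q,\ \ell\mapsto\frac{\ell(w)\ell(w')}{\ell(v)}\Big\rangle .\]
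This is a $\GL(V)$-equivariant version of the classical Fantappi\`e transform \cite{APS}. Its derivatives are
\begin{equation}\label{eq:moments}
\nabla^{m-1}\Ff q(v)(w_0,\dots,w_m)=(-1)^{m-1}(m-1)!\,\Big\langle q,\frac{\ell(w_0)\cdots\ell(w_m)}{\ell(v)^m}\Big\rangle .
\end{equation}
In the affine chart $\{\ell:\ell(v)=1\}$, $q$ is an ordinary compactly supported distribution, and \eqref{eq:moments} gives all its moments. So \emph{$q$ is determined by the germ of $\Ff q$ at any point}.

Let $\Pp_\eta$ be the space of homogeneous maps $V\setminus H_\eta\to V$ that are polynomial on $A_\eta$. The degree of such a map is the degree of this polynomial.

\begin{lem}\label{lem:point}
For $P\in\Pp_\eta$ there is a unique distribution $q[P]$ supported at $\xi^*(\eta)$ with $\Ff q[P]=\nabla^2P$. It is balanced and has order at most $\deg P$, and every balanced distribution supported at $\xi^*(\eta)$ arises in this way. The distribution $\delta_\eta:\psi\mapsto d\psi(\ell_\eta)\in V$ is the identity on the space $V$ of linear functions, and
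\[\Ff\delta_\eta=\nabla^2\big(v\log|\ell_\eta(v)|\big).\]
\end{lem}
\begin{proof}
Complete $\ell_\eta$ to a basis $\ell_\eta,y_1,\dots,y_{d-1}$ of $V^*$. The distributions supported at $\xi^*(\eta)$ are the combinations, with coefficients in $V$, of the functionals $\psi\mapsto\partial_b^\beta\psi(\ell_\eta+\sum b_iy_i)|_{b=0}$. The balanced ones are those that only involve $|\beta|\geq2$. The kernel of $\Ff$ is the Hessian in $v$ of $\ell(v)\log|\ell(v)|$. So for $|\beta|\geq2$ the transform of such a functional is a nonzero multiple of $\nabla^2(y^\beta\ell_\eta^{1-|\beta|})$. Differentiating $\ell(v)\log|\ell(v)|$ once in $\ell$ gives the last formula.
\end{proof}

\section{Strategy of proof}\label{sec:strategy}
Consider first a Fuchsian group acting on the circle, and a cocycle $c$ with values in the vector fields. We look for a vector field $X$ such that $c(\g)=X-\g X$ up to projective fields. If $\g_n\to\eta$, then $\g_n^{-1}$ contracts the complement of $\eta$, so the Schwarzian of $\g_nX$ (here, its third derivative) tends to zero there. The Schwarzian of $X$ must therefore be the limit of that of $c(\g_n)$. This limit exists, and it depends on $\eta$ with H\"older exponent $2$. On the limit set of a surface with boundary, the variation of such a function would be a sum over the gaps, as in Basmajian's identity. On the whole circle the function is constant, and this produces $X$.

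In higher dimension the contraction is not conformal, and the Schwarzians need not converge. Only derivatives of high order do. We obtain a candidate solution $u_\eta$ on the chart $B_\eta$, defined up to polynomials of high degree. As the meaning of ``polynomial'' changes with $\eta$, the H\"older estimate no longer says that $u_\eta$ is constant. It says that $\nabla^2(u_\eta-u_{\eta'})$ is the Fantappi\`e transform of a distribution carried by a path from $\eta$ to $\eta'$ in the dual limit set (Proposition \ref{prop:sewing}). The key point is that convexity forces this distribution to be carried by the endpoints (Proposition \ref{prop:endpoints}), so that it can be absorbed into $u_\eta$ and $u_{\eta'}$.

A second difficulty is that the set of $\eta$ for which $B_\eta$ contains a given point can be disconnected. The solutions obtained from different components are compared in Proposition \ref{prop:jumps}.

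Finally, to pass to Theorem \ref{thm:main} we need to solve the cohomological equation with estimates. These follow from another connectedness property: the directions in $\G$ along which a given covector is expanded form a connected set (Lemma \ref{lem:connected}).

\section{Infinitesimal rigidity}\label{sec:coh}
In this section we prove Theorem \ref{thm:coh}. The vanishing of $H^0$ follows from Lemma \ref{lem:contraction}, applied to divergence-free lifts. Fix a cocycle with values in $\fX/\fg$, and lift it to a map $c:\G\to\Hh(V)$ with $c(1)=0$ and
\[c(\g\g')\equiv c(\g)+\g c(\g')\pmod{\End(V)}.\]

\subsection{Potentials}
Fix $N\geq2$ with $\eps N\geq A(V)+2\kappa$.

\begin{lem}\label{lem:potentials}
There are smooth homogeneous maps $u_\eta:V\setminus H_\eta\to V$ with the following properties.
\begin{enumerate}
\item The map $E_{\g,\eta}:=c(\g)+\g u_\eta-u_{\g\eta}$ belongs to $\Pp_{\g\eta}$.
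\item Given $s,s'\in\partial\G$ and $0<t\leq1$ with $|s-s'|\leq t$, there are $P\in\Pp_s$ and $P'\in\Pp_{s'}$, of degree less than $N$, such that for all $k$ and all compact sets $K\subset V\setminus(H_s\cup H_{s'})$
\[\|u_s-u_{s'}-P-P'\|_{C^k(K)}\leq Ct^2.\]
The constant $C$ only depends on $k$, $K$ and a lower bound for $\dist(K,H_s\cup H_{s'})$.
\end{enumerate}
\end{lem}
\begin{proof}
For $f\in\Hh(V)$, let $T_\eta f\in\Pp_\eta$ be the Taylor polynomial of degree $N-1$ of $f|_{A_\eta}$ at the point of $A_\eta$ closest to the origin. Take a ray $(\g_n)$ converging to $\eta$. Up to a linear map, $c(\g_{n+1})-c(\g_n)$ equals $\g_nc(\g_n^{-1}\g_{n+1})$, and $c(\g_n^{-1}\g_{n+1})$ takes finitely many values. By Lemma \ref{lem:contraction} and Taylor's formula, the limit
\[u_\eta=\lim_{n\to\infty}(1-T_\eta)c(\g_n)\]
exists in $C^\infty(V\setminus H_\eta)$, and
\begin{equation}\label{eq:tail}
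\|u_\eta-(1-T_\eta)c(\g)\|_{C^k(K)}\leq Ce^{-2\kappa n}
\end{equation}
whenever $\g$ is at bounded distance from $\g_n$.

The sequence $\g\g_n$ stays at bounded distance from a ray converging to $\g\eta$. By \eqref{eq:tail}, $E_{\g,\eta}$ is then a limit of elements of $\Pp_{\g\eta}$ of degree less than $N$, which proves (1). For (2), choose $n$ with $e^{-\kappa(n+1)}<t\leq e^{-\kappa n}$. By \eqref{eq:visual}, the estimate \eqref{eq:tail} holds for $s$ and $s'$ with the same $\g$. Take $P=-T_sc(\g)$ and $P'=T_{s'}c(\g)$.
\end{proof}

\subsection{An identity between potentials}
For a Lipschitz path $I$ in $\partial\G$, let $O_I=V\setminus\bigcup_{s\in I}H_s$. We call $I$ \emph{admissible} if this open set is nonempty. In case (C) every path is admissible, since $O_I$ contains the cone over $\Omega$. Any path that misses a point $\eta$ is admissible, since $O_I$ contains $\xi^1(\eta)\setminus0$. In case (H) we reserve the word for such paths.

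\begin{prop}\label{prop:sewing}
For every admissible path $I$ from $\eta$ to $\eta'$ there is a unique distribution $q_I$, supported in $\xi^*(I)$, such that
\[\nabla^2(u_\eta-u_{\eta'})=\Ff q_I\qquad\text{on }O_I.\]
It is balanced.
\end{prop}
\begin{proof}
Divide the parameter interval into $2^j$ equal parts, with $j$ large. For consecutive points $s,s'$ of this subdivision, apply Lemma \ref{lem:potentials}(2) with $t={\rm const}\cdot2^{-j}$ and set $r(s,s')=q[P]+q[P']$. Let $q^{(j)}$ be the sum of these $2^j$ balanced distributions. On compact subsets of $O_I$ we have
\begin{equation}\label{eq:local}
\|\nabla^2(u_s-u_{s'})-\Ff r(s,s')\|_{C^k}=O(4^{-j}),
\end{equation}
so $\Ff q^{(j)}\to\nabla^2(u_\eta-u_{\eta'})$. It remains to show that $q^{(j)}$ converges.

Fix $v\in O_I$ and a closed ball $B$ containing $\xi^*(I)$ in the chart $\{\ell(v)=1\}$. The difference $q^{(j)}-q^{(j+1)}$ is a sum of $2^j$ terms of the form
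\[r=r(s,s'')-r(s,s')-r(s',s'').\]
Each term has order less than $N$ and is supported on three points. By \eqref{eq:local} and \eqref{eq:moments}, its moments of degree at most $3N$ are $O(4^{-j})$.

We now use Kergin interpolation \cite{Ker,MM}. Given $\psi\in C^m(B)$ and nodes $p_0,\dots,p_m\in B$, not necessarily distinct, the polynomial
\[b\mapsto\sum_{k=0}^m\int_{\Delta_k}\nabla^k\psi(t_0p_0+\dots+t_kp_k)(b-p_0,\dots,b-p_{k-1})\,dt,\]
where $\Delta_k$ is the standard simplex, has the same derivatives of order less than $N$ as $\psi$ at every node that is repeated $N$ times. Its coefficients are $O(\|\psi\|_{C^m})$, uniformly in the nodes. Taking as nodes the three points, each repeated $N$ times, we get $|\langle r,\psi\rangle|\leq C4^{-j}\|\psi\|_{C^{3N}(B)}$. So $q^{(j)}$ converges in the dual of $C^{3N}(B)$.
\end{proof}

By uniqueness, $q_I$ is additive under subdivision and changes sign when $I$ is reversed. Moreover
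\begin{equation}\label{eq:equiv}
\g q_I=q_{\g I}+q[E_{\g,\eta}]-q[E_{\g,\eta'}].
\end{equation}

\subsection{Localization at the endpoints}
The next proposition is the main step.

\begin{prop}\label{prop:endpoints}
For every admissible path $I$ from $\eta$ to $\eta'$, the distribution $q_I$ is supported in $\{\xi^*(\eta),\xi^*(\eta')\}$.
\end{prop}
\begin{proof}
In case (C), $q_I$ is determined by its transform on the cone over $\Omega$, so it only depends on $\eta$ and $\eta'$. Since $\partial\G$ is a sphere of dimension at least two, we can choose $I$ to avoid any third point.

In case (H) we can assume, by uniqueness, that $I$ is an embedded arc. Let $Z$ be the set of $s\in\partial\G$ such that $\xi^*(s)\in\supp q_I$ for an arc $I$ containing $s$ in its interior. By additivity the choice of the arc is irrelevant, so $Z$ is closed. By \eqref{eq:equiv} it is $\G$-invariant. By minimality it suffices to find one point outside $Z$.

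Take $\g\neq1$ with positive eigenvalues $\lambda_1>\dots>\lambda_d$ (any nontrivial square will do), and let $e_1,\dots,e_d$ be corresponding eigenvectors. We will show that $\g^-\notin Z$. Let $I$ be an arc from $\eta$ to $\eta'$ that contains $\g^-$ in its interior and misses $\g^+$. We work in the chart $\{\ell(e_1)=1\}$, with coordinates $b_k=\ell(e_k)$ for $k\geq2$. It contains $\xi^*(I)$, its origin is $\xi^*(\g^-)$, and $\g^{-1}$ acts on it by $b_k\mapsto\mu_kb_k$, where $\mu_k=\lambda_k/\lambda_1<1$.

For the point $[e_3]$, the multiplicities of $\g^-$ and $\g^+$ are $2$ and $d-3$, so there is no other root. By Lemma \ref{lem:roots}(3) we can assume that
\[b_3>0\quad\text{on }\xi^*(I\setminus\{\g^-\}).\]
The arc $\g^{-1}I$ lies in the interior of $I$. By additivity and \eqref{eq:equiv}, the distribution $q'=q_I-\g^{-1}q_I$ is supported in $\{b_3\geq r\}$ for some $r>0$.

Fix a monomial $b^\beta$ and an integer $m>|\beta|$, and set
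\[F(\tau)=\big\langle q_I,\,b^\beta(\tau+b_3)^{-m}\big\rangle,\qquad F'(\tau)=\big\langle q',\,b^\beta(\tau+b_3)^{-m}\big\rangle .\]
(The prime does not denote a derivative.) These functions are holomorphic on $\C\setminus(-\infty,0]$ and $\C\setminus(-\infty,-r]$ respectively. For $\tau>0$ we have $e_3+\tau e_1\in O_I$. By \eqref{eq:moments}, $F(\tau)$ is a constant multiple of a fixed partial derivative of $u_\eta-u_{\eta'}$ at $e_3+\tau e_1$. Since $e_3\notin H_\eta\cup H_{\eta'}$, it follows that \emph{$F(\tau)$ is bounded as $\tau\downarrow0$}.

The identity $q_I=\g^{-1}q_I+q'$ gives $F(\tau)=\lambda_1\mu^\beta\mu_3^{-m}\g^{-1}F(\tau/\mu_3)+F'(\tau)$, that is,
\[F(\tau)=M\big(F(\mu_3\tau)-F'(\mu_3\tau)\big),\qquad M=\lambda_1^{-1}\mu^{-\beta}\mu_3^{m}\,\g\in\End(V).\]
Choose $m$ so large that $\|M\|<1$. Iterating, and using that $F$ is bounded, we get
\[F(\tau)=-\sum_{j\geq1}M^jF'(\mu_3^j\tau)\qquad\text{for }\tau>0.\]
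The right-hand side is holomorphic on $\C\setminus(-\infty,-r]$.

Let $\nu$ be the push-forward of $b^\beta q_I$ by $b_3$. It is a compactly supported distribution on $\R$ that vanishes on $(-\infty,0)$. The jump of $F$ across the real axis at $\tau$ is a nonzero multiple of $\nu^{(m-1)}(-\tau)$. Hence $\nu^{(m-1)}$, and therefore $\nu$, vanishes on $(-\infty,r)$. The number $r$ does not depend on $\beta$. So for every $\varphi\in C_c^\infty(-\infty,r)$ all moments of $\varphi(b_3)q_I$ vanish. This means that $q_I$ vanishes on $\{b_3<r\}$, and $\g^-\notin Z$.
\end{proof}

For $x\in\PP$ we set $U_x=\{\eta\in\partial\G: x\in B_\eta\}$.

\begin{cor}\label{cor:local}
There are smooth vector fields $X_\eta$ on $B_\eta$ such that
\begin{enumerate}
\item $\pi(c(\g))+\g X_\eta-X_{\g\eta}\in\fg$ for all $\g$ and $\eta$;
\item for every $x\in\PP$, the function $\eta\mapsto\Ss X_\eta(x)$ is locally constant on $U_x$.
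\end{enumerate}
\end{cor}
\begin{proof}
Let $q_\eta$ be the part of $q_I$ supported at $\xi^*(\eta)$, where $I$ is an admissible path from $\eta$ to another point. It does not depend on $I$. Indeed, by additivity two such paths can be shortened until the reverse of one, followed by the other, is admissible. The distribution of this concatenation has no part at $\xi^*(\eta)$, by Proposition \ref{prop:endpoints}. Thus
\[q_I=q_\eta-q_{\eta'},\qquad \g q_\eta=q_{\g\eta}+q[E_{\g,\eta}].\]

Since $q_I$ and $q[E_{\g,\eta}]$ are balanced, the restriction of $q_\eta$ to linear functions is an endomorphism of $V$ that does not depend on $\eta$ and commutes with $\G$. It preserves an attracting line $\xi^1(\g^+)$, with some eigenvalue $\vartheta$. The orbit of this line spans $V$, so the endomorphism is $\vartheta\,\Id$. By Lemma \ref{lem:point} we can write $q_\eta=q[P_\eta]+\vartheta\delta_\eta$ with $P_\eta\in\Pp_\eta$. We set $X_\eta=\pi(u_\eta-P_\eta)$.

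As $\g\delta_\eta=\delta_{\g\eta}$, the map $\g P_\eta-P_{\g\eta}-E_{\g,\eta}\in\Pp_{\g\eta}$ has zero Hessian and is linear. This gives (1). On $O_I$ the homogeneous map
\[(u_\eta-P_\eta)-(u_{\eta'}-P_{\eta'})-\vartheta\,v\log\big|\ell_\eta(v)/\ell_{\eta'}(v)\big|\]
has zero Hessian, so it is locally linear. Its last term is radial and is killed by $\pi$. Hence $\Ss X_\eta=\Ss X_{\eta'}$ on $\PP(O_I)$. Applying this to short paths gives (2).
\end{proof}

\subsection{Gluing}
We write $\sigma_\eta=\Ss X_\eta$. By Corollary \ref{cor:local}(1), the differences $\sigma_\eta-\sigma_{\eta'}$ are $\G$-equivariant.

\begin{prop}\label{prop:jumps}
We have $\sigma_\eta=\sigma_{\eta'}$ on $B_\eta\cap B_{\eta'}$ for all $\eta,\eta'$.
\end{prop}
\begin{proof}[Proof in case {\rm (H)}]
Let $C_s=\PP(H_s)\setminus\PP(\xi^{d-2}(s))$ be the set of points having a simple root at $s$. For $x\in C_s$ define the jump
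\[J_s(x)=\sigma_{s^+}(x)-\sigma_{s^-}(x),\]
where $s^+$ is slightly after $s$ and $s^-$ slightly before it. By Lemma \ref{lem:roots}(1), the same $s^\pm$ can be used for all nearby pairs $(s,x)$. So $J_s(x)$ is continuous in $(s,x)$, smooth in $x\in C_s$, and equivariant. If $x$ has only simple roots, then
\begin{equation}\label{eq:sum}
\sum_{s\text{ root of }x}J_s(x)=0 .
\end{equation}
By Lemma \ref{lem:roots}(2), it is enough to show that each jump vanishes at such points. Call $s$ \emph{periodic} if $s=\g^+$ for some $\g\neq1$. In that case $J_s$ is polynomial on $C_s$, by Lemma \ref{lem:poly}.

\emph{Suppose that $d$ is even.} By Lemma \ref{lem:roots}(1) and (4), the points whose only root is $s$ form a nonempty open subset of $C_s$. There $J_s=0$ by \eqref{eq:sum}. So $J_s$ vanishes identically for periodic $s$, and by continuity for all $s$.

\emph{Suppose that $d\geq5$ is odd.} If $s\neq t$ are periodic, the same argument gives $J_s+J_t=0$ on a nonempty open subset of $C_s\cap C_t$. Both terms are rational on $\PP(H_s\cap H_t)$, so this holds on all of $C_s\cap C_t$. For three distinct periodic points we get $J_s=-J_t=J_{t'}=-J_s$ on $C_s\cap C_t\cap C_{t'}$. By continuity, $J_s(x)=0$ whenever $x$ has at least three simple roots. This covers a nonempty open subset of $C_s$, because there are points with $d-1$ simple roots and sign changes persist. We conclude as before.

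\emph{Suppose that $d=3$.} In view of \eqref{eq:sum} we only need to consider points $x=H_s\cap H_t$ with $s\neq t$, and by continuity we can assume that $(s,t)=(\g^+,\g^-)$. Then $\g$ fixes $x$ and $J_s(x)$. After squaring $\g$, its eigenvalues on $T_x\PP$ satisfy $\lambda>1>\mu>0$. Its eigenvalues on $\Tt_x$ are $\lambda^{-1}$, $\mu^{-1}$, $\mu\lambda^{-2}$ and $\lambda\mu^{-2}$. None of them is $1$, so $J_s(x)=0$.
\end{proof}

\begin{proof}[Proof in case {\rm (C)}]
If $x\in\overline\Omega$, then $U_x$ is a sphere with at most one point removed, and it is connected. Choose $\ell_\eta$ positive on the cone over $\Omega$. If $x=[v]\notin\overline\Omega$, then $U_x$ has exactly two components, given by the sign of $\ell_\eta(v)$. Let $J(v)$ be the value of $\sigma_\eta(x)$ on the positive component minus its value on the negative one. Then $J$ is a smooth $\G$-invariant section of $\Tt$ over the double cover of $\PP\setminus\overline\Omega$, and we have to show that it vanishes. By \cite[Th\'eor\`eme 3.6]{Ben00}, either $\G\cap\SL(V)$ is Zariski dense in $\SL(V)$ or $\Omega$ is an ellipsoid.

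In the first case, by \cite{PR}, $\G\cap \SL(V)$ contains an element $\g$ that has real eigenvalues of distinct moduli and generates a Zariski dense subgroup of a maximal torus. After squaring, the eigenvalues are positive. The hyperplane $\PP(H_{\g^+})$ meets $\overline\Omega$ only at $\xi^1(\g^+)$, so $J$ is defined on the affine space of Lemma \ref{lem:poly}, and is polynomial there. This polynomial is invariant under the torus, and hence under the homotheties of the chart. The homothety of ratio $t$ multiplies its part of degree $j$ by $t^{-j-1}$, so the polynomial is zero. Thus $J$ vanishes along $\PP(H_{\g^+})$ and its $\G$-translates. By minimality their union is dense in $\PP\setminus\overline\Omega$.

In the second case a subgroup $\G_0$ of finite index is a cocompact lattice in $L=\SO_0(d-1,1)$, and the double cover is the de Sitter space $L/L_0$, where $L_0=\SO_0(d-2,1)$ fixes a point $v_0$. The map $g\mapsto(g^{-1}J)(v_0)$ is defined on $\G_0\backslash L$, so its image is compact. The image is also $L_0$-invariant. Since $L_0$ is generated by $\R$-diagonalizable one-parameter groups, the image consists of $L_0$-fixed tensors. But $L_0$ fixes no nonzero tensor of order three, except for the multiples of the volume form when $d=4$, and these do not belong to $\Tt$. So $J=0$.
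\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coh}]
By Proposition \ref{prop:jumps}, the differences $X_\eta-X_{\eta'}$ form a \v Cech cocycle with values in the constant sheaf $\fg$. As $H^1(\PP,\R)=0$, there is $X\in\fX$ that differs from each $X_\eta$ by an element of $\fg$. Corollary \ref{cor:local}(1) then gives $\pi(c(\g))\equiv X-\g X$ modulo $\fg$.
\end{proof}

\section{A tame estimate}\label{sec:tame}
The space $\Hom(\G,G)$ can be singular in case (C). We therefore work with arbitrary tuples $\rho\in G^S$ close to $\rho_0$, which we view as representations of the free group on $S$. An element $c\in\fX^S$ extends to words by the rule $c(ww')=c(w)+\rho(w)c(w')$. For $X\in\fX$ we set $(d_\rho X)(w)=\rho(w)X-X$.

We use the round metric on $\PP$, and the Sobolev norms $\|X\|_r=\|(1+\Delta)^{r/2}X\|_{L^2}$ for integers $r$, where $\Delta=\nabla^*\nabla$. Let $\Rr$ be a finite set of pairs of words that are equal in $\G$. The corresponding \emph{defect} of $c$ is
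\[\dfc_\rho(c)=\sum_{(w,w')\in\Rr}\ \min_{z\in\fg}\|c(w)-c(w')-z\|_{r_0}.\]

\begin{prop}\label{prop:tame}
There are $\Rr$, an integer $r_0\geq d$, a neighborhood $\Uu$ of $\rho_0$ in $G^S$ and constants $C,C_r$ with the following property. For all $\rho\in\Uu$ and $c\in\fX^S$ there are $X\in\fX$ and $z\in\fg^S$ such that
\[\|X\|_r\leq C_r\|c\|_r\quad(r\geq r_0),\qquad|z|\leq C\|c\|_{r_0},\]
\[\|c-d_\rho X-z\|_{r_0}\leq C\dfc_\rho(c-d_\rho X-z).\]
\end{prop}

\subsection{Expanding directions}
A nonzero covector at $[v]\in\PP$ is an endomorphism $\zeta=v\otimes\varphi$ of $V$ with $\varphi(v)=0$. Its norm is the operator norm, and $G$ acts by conjugation. For $\zeta$ in the cosphere bundle $S^*\PP$ and $g\in G$ we set
\[h_\zeta(g)=\log\frac{|g^{-1}\zeta g|}{|\zeta|}.\]
We have $h_\zeta(gg')=h_\zeta(g)+h_{g^{-1}\cdot\zeta}(g')$. In particular $h_\zeta$ is Lipschitz on the Cayley graph, with a constant $\Lambda$ that does not depend on $\zeta$.

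Let $E_\zeta$ be the set of $\eta$ such that $\zeta$ preserves $\xi^k(\eta)$ for all $k\in\Theta$. If $\eta\notin E_\zeta$, we can apply \eqref{eq:anosov} to a vector $w\in\xi^k(\eta)$ and its image $\zeta w\notin\xi^k(\eta)$. This gives
\begin{equation}\label{eq:diverge}
h_\zeta(\g_n)\geq\eps n-C
\end{equation}
along rays converging to $\eta$, where $C$ is locally uniform on the open set $\{(\zeta,\eta):\eta\notin E_\zeta\}$.

\begin{lem}\label{lem:connected}
For every $\zeta$, the set $\partial\G\setminus E_\zeta$ is nonempty and connected.
\end{lem}
\begin{proof}
In case (H), $E_\zeta$ has at most one point, because a nonzero nilpotent endomorphism cannot preserve two transverse full flags.

In case (C), if $\eta\in E_\zeta$ then $\xi^1(\eta)\subset\ker\varphi$ and $v\in H_\eta$. If $\PP(\ker\varphi)$ misses $\Omega$, then $E_\zeta$ has at most one point, by strict convexity. Otherwise $E_\zeta$ is contained in the equator $\partial\Omega\cap\PP(\ker\varphi)$. It is not the whole equator, because the supporting hyperplanes of $\Omega\cap\PP(\ker\varphi)$ have no common point. So the two hemispheres are joined in the complement of $E_\zeta$.
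\end{proof}

\begin{lem}\label{lem:paths}
There are a finite smooth partition of unity $(\chi_i)$ on $S^*\PP$ and elements $g_i\in\G$ such that
\begin{enumerate}
\item $h_\zeta(g_i)>1$ for $\zeta\in\supp\chi_i$;
\item if $a\in S$ and $\zeta\in\supp\chi_i\cap a\cdot\supp\chi_j$, then $g_i$ and $ag_j$ are joined by an edge path on whose vertices $h_\zeta>1$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:diverge} and compactness we can choose the partition of unity, rays $(\g^i_n)$ converging to points $\eta_i$, and an integer $m$, so that for $\zeta\in\supp\chi_i$ we have $\eta_i\notin E_\zeta$ and $h_\zeta(\g_n^i)>1+\Lambda$ for all $n\geq m$. Set $g_i=\g^i_m$.

For $\zeta$ as in (2) we have $h_\zeta>1$ on $(\g_n^i)_{n\geq m}$ and on $(a\g^j_n)_{n\geq m}$. By Lemma \ref{lem:connected}, the limits $\eta_i$ and $a\eta_j$ are joined by a path in $\partial\G\setminus E_\zeta$. Given $n$, subdivide this path into steps of size at most $e^{-\kappa n}$, and consider the points at time $n$ on rays converging to the subdivision points. By \eqref{eq:visual} they form a chain from $\g^i_n$ to $a\g^j_n$ whose steps are bounded independently of $n$. On this chain $h_\zeta\geq\eps n-C$. For large $n$, filling in the steps gives the required path.
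\end{proof}

\subsection{A homotopy formula}
We use the standard calculus of pseudodifferential operators \cite[Section 18.1]{Hor}. Fix a continuous linear map $\Op$ that associates to $\theta\in C^\infty(S^*\PP)$ an operator of order zero on $\fX$ with principal symbol $\theta\cdot\Id$, and such that $\Op(1)=\Id$. Since $h_\zeta=h_{-\zeta}$ and $E_\zeta=E_{-\zeta}$, all our symbols can be taken even, so that these operators can be taken real.

Suppose that $h_\zeta(g)>1$ on $\supp\theta$. Then, for $r\geq0$,
\begin{equation}\label{eq:LYone}
\|\Op(\theta)\,gX\|_r\leq Ce^{-r}\|X\|_r+C_r\|X\|_{r-1},
\end{equation}
where $C$ does not depend on $r$. Indeed, the operator $(1+\Delta)^{r/2}\Op(\theta)\,g\,(1+\Delta)^{-r/2}g^{-1}$ has order zero and principal symbol $\theta(\zeta)e^{-rh_\zeta(g)}$. The constants are uniform when $g$ varies in a compact set and $\theta$ in a bounded one.

We call a family of operators $K$ \emph{essentially contracting} if there are $r_0$ and $C_r$ such that
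\begin{equation}\label{eq:LY}
\|KX\|_r\leq\tfrac14\|X\|_r+C_r\|X\|_0\qquad\text{for all }r\geq r_0.
\end{equation}
By interpolation, this holds for finite sums of operators as in \eqref{eq:LYone} and of operators that are uniformly bounded from $H^{r-1}$ to $H^r$ for all $r$. We refer to the latter as lower order terms.

Choose words $p_i$ representing $g_i$, and set
\[T_\rho c=-\sum_i\Op(\chi_i)\,c(p_i).\]

\begin{lem}\label{lem:homotopy}
There is a finite set $\Rr$, containing $(w,1)$ for each relator $w$ of a finite presentation of $\G$, such that for $\rho$ near $\rho_0$
\[T_\rho d_\rho=1-K_\rho,\qquad c-d_\rho T_\rho c=L_\rho c+\sum_{(w,w')\in\Rr}M_\rho^{w,w'}\big(c(w)-c(w')\big).\]
The families $K_\rho$ and $L_\rho$ are essentially contracting, and the operators $M_\rho^{w,w'}$ are uniformly bounded on each $H^r$.
\end{lem}
\begin{proof}
We have $K_\rho=\sum_i\Op(\chi_i)\rho(p_i)$, which is essentially contracting by Lemma \ref{lem:paths}(1). Let $a\in S$, and put $\chi_{ij}=\chi_i\cdot(\chi_j\circ\rho(a)^{-1})$. Moving $\rho(a)$ past $\Op(\chi_j)$ we find, up to lower order terms,
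\[(c-d_\rho T_\rho c)(a)=\sum_{i,j}\Op(\chi_{ij})\big(c(ap_j)-c(p_i)\big).\]

Fix $i$ and $j$. By Lemma \ref{lem:paths}(2) and compactness there are finitely many functions $\theta_k$, whose sum is $1$ near $\supp\chi_i\cap a\cdot\supp\chi_j$, and edge paths from $g_i$ to $ag_j$, labeled by words $w_k$, such that $h_\zeta>1$ along the $k$-th path for all $\zeta\in\supp\theta_k$. For $\rho$ near $\rho_0$ these strict inequalities persist, and $\chi_{ij}=\sum_k\theta_k\chi_{ij}$. We put the pairs $(ap_j,p_iw_k)$ in $\Rr$ and write
\[c(ap_j)-c(p_i)=\big(c(ap_j)-c(p_iw_k)\big)+\rho(p_i)c(w_k).\]
The last term is a sum of terms $\pm\rho(u)c(b)$, where $b\in S$ and $u$ represents a vertex of the $k$-th path. After we apply $\Op(\theta_k\chi_{ij})$, each of them satisfies \eqref{eq:LYone}.
\end{proof}

We fix $r_0\geq d$ so that \eqref{eq:LY} holds for $K_\rho$ and $L_\rho$. By a \emph{cutoff} we mean the orthogonal projection $\Pi$ onto the sum of the eigenspaces of $\Delta$ below some level.

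\begin{lem}\label{lem:neumann}
If a family $K$ satisfies \eqref{eq:LY}, there is a cutoff $\Pi$ such that $\sum_{j\geq0}((1-\Pi)K)^j$ converges in operator norm on $H^r$ for every $r\geq r_0$, uniformly in the family.
\end{lem}
\begin{proof}
By \eqref{eq:LY} there is a cutoff $\Pi'$ such that $K(1-\Pi')$ has norm at most $1/3$ on $H^{r_0}$. The operators $K\Pi'$ are uniformly bounded from $H^{r_0}$ to $H^{r_0+1}$. So for a large cutoff $\Pi$ the operator $K'=(1-\Pi)K$ has norm at most $1/2$ on $H^{r_0}$. Iterating \eqref{eq:LY} now gives $\|K'^jX\|_r\leq4^{-j}\|X\|_r+C_r'2^{-j}\|X\|_{r_0}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Apply Lemma \ref{lem:neumann} to $K_\rho$ and set
\[Q_\rho=\sum_{j\geq0}\big((1-\Pi)K_\rho\big)^j(1-\Pi)T_\rho,\qquad P_\rho=1-d_\rho Q_\rho.\]
These operators are uniformly bounded on each $H^r$ with $r\geq r_0$, and they are strongly continuous in $\rho$. From $T_\rho d_\rho=1-K_\rho$ we get that $(1-\Pi)T_\rho d_\rho Q_\rho=(1-\Pi)T_\rho$, and that $Q_\rho d_\rho$ is the identity on $\ker\Pi$. So $P_\rho$ is a projection onto
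\[\Sigma_\rho=\{c:(1-\Pi)T_\rho c=0\},\]
and it vanishes on $d_\rho(\ker\Pi)$. For $c\in\Sigma_\rho$, Lemma \ref{lem:homotopy} reads
\begin{equation}\label{eq:slice}
c=L_\rho c+d_\rho\Pi T_\rho c+\sum M_\rho^{w,w'}\big(c(w)-c(w')\big).
\end{equation}
Since $\fg$ and $\im\Pi$ are finite-dimensional, this implies
\begin{equation}\label{eq:apriori}
\|c\|_{r_0}\leq C\big(\dfc_\rho(c)+\|c\|_0\big)\qquad\text{for }c\in\Sigma_\rho.
\end{equation}

Define $e_\rho(Y,z)=P_\rho(d_\rho Y+z)$ on the finite-dimensional space $\im\Pi\oplus\fg^S$, and let $E$ be a complement of $\ker e_{\rho_0}$. For $\rho$ near $\rho_0$, the maps $e_\rho|_E$ are uniformly bounded below in $L^2$. Given $c\in\fX^S$, choose $(Y,z)\in E$ so that $P_\rho c-e_\rho(Y,z)$ is $L^2$-orthogonal to $e_\rho(E)$. Then $|Y|+|z|\leq C\|c\|_{r_0}$ and
\[P_\rho c-e_\rho(Y,z)=c-d_\rho X-z,\qquad\text{where }X=Y+Q_\rho(c-d_\rho Y-z).\]
The first two estimates follow. It remains to show that, for $\rho$ near $\rho_0$, we have $\|c\|_{r_0}\leq C\dfc_\rho(c)$ for all $c\in\Sigma_\rho$ orthogonal to $e_\rho(E)$.

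Otherwise there are $\rho_j\to\rho_0$ and such elements $c_j$, with $\|c_j\|_{r_0}=1$ and $\dfc_{\rho_j}(c_j)\to0$. A subsequence converges weakly in $H^{r_0}$ and strongly in $L^2$. By \eqref{eq:apriori} the limit $c$ is nonzero. It belongs to $\Sigma_{\rho_0}$, is orthogonal to $e_{\rho_0}(E)$, and has zero defect. By \eqref{eq:slice}, $c-L_{\rho_0}c$ is smooth. By Lemma \ref{lem:neumann} applied to $L_{\rho_0}$, so is $c$. Thus $c$ defines a cocycle of $\G$ with values in $\fX/\fg$, and Theorem \ref{thm:coh} gives $c=d_{\rho_0}X+z$ with $X\in\fX$ and $z\in\fg^S$. But then
\[c=P_{\rho_0}c=e_{\rho_0}(\Pi X,z)\in e_{\rho_0}(E),\]
a contradiction.
\end{proof}

\section{Differentiable rigidity}
\subsection{Proof of Theorem \ref{thm:main}}
We write $|\cdot|_r$ for the $C^r$ norm, and $\Exp(X)$ for the map $x\mapsto\exp_xX(x)$. We use the standard interpolation inequalities, smoothing operators, and estimates for composition and inversion of diffeomorphisms \cite[Part II]{Ham}. Fix $k=r_0+d+2$.

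\begin{lem}\label{lem:step}
Let $\alpha$ be a smooth action of $\G$ with $\alpha(a)=\Exp(c(a))\circ\rho(a)$ for $a\in S$, where $\rho\in\Uu$ and $|c|_k$ is small. For every $t\geq1$ there are $Y\in\fX$, $\rho'\in G^S$ and $c'\in\fX^S$ such that
\[\Exp(Y)\circ\alpha(a)\circ\Exp(Y)^{-1}=\Exp(c'(a))\circ\rho'(a).\]
They satisfy $\dist(\rho,\rho')+|Y|_1\leq C|c|_k$ and $|Y|_r\leq C_r|c|_{r+k}$, and for $r\geq k$
\[|c'|_0\leq C|c|_k^2+C_rt^{k-r}|c|_r,\qquad1+|c'|_r\leq C_rt^k(1+|c|_r).\]
\end{lem}
\begin{proof}
For a fixed word $w$, Taylor's formula gives $\alpha(w)=\Exp(c(w)+q_w)\circ\rho(w)$ with $|q_w|_{r_0+1}\leq C|c|_k^2$. If $(w,w')\in\Rr$, then $\alpha(w)=\alpha(w')$. It follows that $\rho(w')=\exp(Z)\rho(w)$ for some $Z\in\fg$ with $|Z|\leq C|c|_k$, and that $|c(w)-c(w')-Z|_{r_0}\leq C|c|^2_k$. Hence
\[\dfc_\rho(c)\leq C|c|_k^2,\qquad\dfc_\rho(d_\rho X)\leq C|c|_k\|X\|_{r_0+1}\quad\text{for all }X\in\fX.\]
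Elements of $\fg^S$ have zero defect. So, by the Sobolev embedding, the elements $X$ and $z$ of Proposition \ref{prop:tame} satisfy
\[|c-d_\rho X-z|_0\leq C|c|_k^2,\qquad|X|_1+|z|\leq C|c|_k,\qquad|X|_r\leq C_r|c|_{r+k}.\]

Let $Y$ be the smoothing of $X$ with parameter $t$. Then $|Y|_r\leq C_r|X|_r$ for all $r$, and for $r\geq k$ we have $|Y|_r\leq C_rt^k|c|_r$ and $|X-Y|_0\leq C_rt^{k-r}|c|_r$. Set $\rho'(a)=\exp(z(a))\rho(a)$. By Taylor's formula, $c'$ differs from $c-d_\rho Y-z$ by $O(|c|_k^2)$ in $C^0$, which gives the bound on $|c'|_0$. The estimates for composition and inversion give $1+|c'|_r\leq C_r(1+|c|_r+|Y|_r)$, and the last bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an integer $R>8k(3k+1)$ and a large number $t_0$, and set $t_{j+1}=t_j^{3/2}$. Starting from $\rho_0$ and from the element $c_0$ determined by $\alpha$, we apply Lemma \ref{lem:step} repeatedly, with $t=t_j$ at step $j$. This produces $\rho_j$, $c_j$ and $Y_j$. We claim that
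\begin{equation}\label{eq:induction}
|c_j|_0\leq t_j^{-1},\qquad1+|c_j|_R\leq t_j^{3k}.
\end{equation}
For $j=0$ this holds if $\alpha$ is $C^R$-close to $\rho_0$. If it holds for $j$, interpolation gives $|c_j|_k\leq t_j^{-7/8}$, provided that $t_0$ is large. The sum $\sum_jt_j^{-7/8}$ is small, so $\rho_j$ stays in $\Uu$ and the lemma applies. It gives
\[|c_{j+1}|_0\leq Ct_j^{-7/4}+C_Rt_j^{4k-R}\leq t_{j+1}^{-1},\qquad1+|c_{j+1}|_R\leq C_Rt_j^{4k}\leq t_{j+1}^{3k},\]
which proves the claim.

Since $t_0\cdots t_{j-1}\leq t_j^2$, for every $r\geq k$ we have
\[1+|c_j|_r\leq C_r^j\,t_j^{2k}(1+|c_0|_r)=O(t_j^{3k}).\]
Interpolating between this and \eqref{eq:induction}, we find that $|c_j|_r$ and $|Y_j|_r$ are $O(t_j^{-1/2})$ for every $r$. So $\Exp(Y_j)\circ\dots\circ\Exp(Y_0)$ converges in $C^\infty$ to a map $h$, and $\rho_j$ converges to a tuple $\rho$. The $C^1$ distance from $h$ to the identity and the distance from $\rho$ to $\rho_0$ are $O(t_0^{-7/8})$. In particular $h$ is a diffeomorphism, and $h\alpha(a)h^{-1}=\rho(a)$ for $a\in S$. This identity shows that $\rho$ is a representation of $\G$. It has the same class as $\rho_0$, because both classes are open.

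For uniqueness, note that a diffeomorphism $h$ of $\PP$ lifts to an odd diffeomorphism of the unit sphere. After a radial rescaling, it lifts to a homogeneous diffeomorphism $\hat h$ of $V\setminus0$ with Jacobian $\pm1$. This lift is unique up to sign, and it is linear if $h$ is projective. Suppose that $h$ conjugates a representation $\rho$ of class (H) or (C), lifted to $\SL^\pm(V)$, to a projective action. Then $\g\mapsto\hat h\rho(\g)\hat h^{-1}$ is a linear representation $W$, and $\hat h$ is an invariant element of $\Hh(W)$. By Lemma \ref{lem:contraction}, $\hat h$ is linear.
\end{proof}

\subsection{Diagonal embeddings}
The diagonal embeddings of hyperbolizations, which are the equality case in \cite{FP}, behave differently on the space $\Ll$ of Lagrangians of $\R^4$.

\begin{prop}\label{prop:flexible}
Let $\G$ be a closed surface group, and let $\rho:\G\to\Sp(4,\R)$ be the composition of a Fuchsian representation with the diagonal embedding of $\SL(2,\R)$. There are smooth actions of $\G$ on $\Ll$, arbitrarily $C^\infty$-close to $\rho$, that are not smoothly conjugate to an action by elements of $\Sp(4,\R)$.
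\end{prop}
\begin{proof}
Let $Q=x_1^2+x_2^2-x_0^2$. The Pl\"ucker embedding identifies $\Ll$ with the quadric
\[\{[x:y]\in\PP(\R^3\oplus\R^2):Q(x)=|y|^2\},\]
where $\G$ acts on $x$ through $\SO_0(Q)$ and trivially on $y$. The complement of the circle $\Ll_0=\{y=0\}$ is the quotient of $M=\{Q=1\}\times S^1$ by $(x,y)\mapsto(-x,-y)$. The region $\{x_0>1\}$ of $M$ embeds as a punctured neighborhood of $\Ll_0$.

Take a diffeomorphism $f$ of $S^1$ close to the identity, such that $\tau(y)=f(-f^{-1}(y))$ is not the antipodal map. Let $\Ll_\tau$ be the quotient of $M$ by $(x,y)\mapsto(-x,\tau y)$, with $\Ll_0$ attached to $\{x_0>1\}$ as before. The action on $M$ induces a smooth action on $\Ll_\tau$, since nothing has changed near $\Ll_0$. Choose a small isotopy $f_t$ with $f_t=f$ near $t=0$ and $f_t=\Id$ for $t\geq1$. The map $(x,y)\mapsto(x,f_{x_0}(y))$ on $\{x_0\geq0\}$ induces a diffeomorphism $\Ll\to\Ll_\tau$. The resulting action on $\Ll$ tends to $\rho$ as $f\to\Id$.

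Let $\g\neq1$. It has a future-pointing null eigenvector $n$ with eigenvalue $\lambda>1$, and a fixed vector $x$ with $Q(x)=1$. Its derivative at $p=[n:0]$ is $\lambda^{-1}\Id$. The unstable curve of the fixed point $(x,y)$ is $t\mapsto(x+tn,y)$. Its two ends reach $p$ from the directions $(x,y)$ and $(-x,\tau y)$. So its closure is smooth for the original action, but has a corner in $\Ll_\tau$ if $\tau y\neq-y$. On the other hand, an element of $\Sp(4,\R)$ that has a fixed point with derivative $\lambda^{-1}\Id$ acts on $\Ll$ as a conjugate of $\rho(\g)$. Hence the new action of $\g$ is not smoothly conjugate to that of any element of $\Sp(4,\R)$.
\end{proof}

We do not know whether Hitchin representations are rigid on the other flag manifolds, or whether Zariski dense maximal representations are rigid on the Lagrangians.

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:open}]
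The map is continuous, and it is injective by the uniqueness in Theorem \ref{thm:main}. The rest of that theorem shows that the actions smoothly conjugate to an element of a given open set of representations form an open set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:contact}]
Let $\alpha$ be the perturbation, and write $h\alpha h^{-1}=\rho$ as in Theorem \ref{thm:main}. Let $\omega$ be the symplectic form, and consider the $1$-form $\theta_v=\omega(v,\cdot)$ on $V\setminus0$. The homogeneous lift of a contactomorphism multiplies $\theta$ by a function $f$ and has Jacobian $f^n$. So the lift with Jacobian $\pm1$ preserves $\theta$ up to sign.

It follows that $\hat h_*\theta$ is an element of $\Hh(V^*)$ which is invariant under $\rho$, after twisting $V^*$ by a character with values in $\{\pm1\}$. By Lemma \ref{lem:contraction} it is linear. As it vanishes on the radial field, it equals $\omega'(v,\cdot)$ for an alternating form $\omega'$. Since $h$ is $C^1$-close to the identity, the line $\R\omega'$ is close to $\R\omega$. Composing $h$ with a projective map close to the identity, we can assume that the two lines coincide. Then $h$ is a contactomorphism, and $\rho$ is a small deformation of $\rho_0$ in $\PSp(2n,\R)$.
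\end{proof}

\end{document}
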